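\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\problem}[3]{\begin{center}\begin{tabular}{|r p{12.5cm}|}\hline
\multicolumn{2}{|l|}{#1}\\ \textit{Input:}& #2\\ \textit{Problem:}& #3\\ \hline
\end{tabular}\end{center}}

\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathsf{P}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\FML}{\mathsf{FML}}
\newcommand{\SIZE}{\mathsf{SIZE}}
\newcommand{\TIME}{\mathsf{TIME}}
\newcommand{\TISP}{\mathsf{TISP}[n^{O(1)},n^{o(1)}]}
\newcommand{\MCSP}{\mathsf{MCSP}}
\newcommand{\Iter}{\mathsf{Iter}}
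\newcommand{\PU}{\P\textit{-uniform-}\SIZE}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\parity}{\mathrm{par}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{\bf Uniform lower bounds\\ above the magnification thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The best lower bounds for explicit problems have long been $n^{3-o(1)}$ for
De Morgan formulas, and $n^{2-o(1)}$ for formulas over the full binary basis
and for branching programs. We pass all three for logspace-uniform families.
For an explicit problem decidable in time $n^{1+\epsilon}$, every such family
of De Morgan formulas has size $n^{3+\Omega(1)}$ infinitely often, and every
such family of full-basis formulas or branching programs has size
$n^{2+\Omega(1)}$ infinitely often. The proof turns shrinkage into an algorithm
that speeds up space-bounded computations. We also show that for every $c$
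some $2^{n^{o(1)}}$-sparse problem in $\P$ cannot even be approximated by
$\P$-uniform circuits of size $n^c$. This bound provably does not localize. It
shows that the general uniform magnification theorem asked for by Atserias and
M\"uller is equivalent to the separation $\P\neq\NP^{\oplus\P}$ that it was
meant to yield.
\end{abstract}

\section{Introduction}

{\em Circuits} and {\em formulas} have gates $\neg,\wedge,\vee$ of fan-in at
most 2 and may use constants. A {\em $B_2$-formula} may use arbitrary gates of
fan-in at most 2. {\em Size} counts all gates, including inputs.
{\em Branching programs} are deterministic, and their size is the number of
nodes. The classes $\SIZE[s]$ and $\FML[s]$ contain the (promise) problems
that have circuits, respectively formulas, of size $\le s(n)$ for all large
$n$. A family has size $n^{a+o(1)}$ if, for each $\eta>0$, its size is
eventually at most $n^{a+\eta}$.

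A family $(F_n)_n$ is {\em $\P$-uniform} if some machine prints $F_n$ on input
$1^n$ in polynomial time. It is {\em small-space uniform} if this machine also
uses only $n^{o(1)}$ work space. Logspace-uniform families are small-space
uniform. A problem is {\em $q$-sparse} if it has at most $q(n)$ strings of
each length $n$. We write $[n]:=\{1,\ldots,n\}$.

\subsection{Where do formula lower bounds stop?}

In 1966 Nechiporuk~\cite{nech} proved lower bounds $n^{2-o(1)}$ for
$B_2$-formulas and branching programs. For formulas, H\aa stad~\cite{hastad}
proved $n^{3-o(1)}$ for a function of Andreev~\cite{andreev}, and
Tal~\cite{tal,talq} improved the lower order factors. None of these exponents
has moved since. Recent subexponential counting algorithms (see~\cite{gaspers})
give slightly superlinear circuit lower bounds for exponential time classes
(see~\cite{ww}), but to our knowledge they leave these three exponents as they
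were.

{\em Magnification}~\cite{os} gives the exponents a second meaning. For a sparse
problem, passing any one of them has large consequences.

\begin{theorem}[\cite{cjw}]\label{thm:cjw}
If some $2^{n^{o(1)}}$-sparse problem in $\NP$ has no formulas of size
$n^{3+o(1)}$, then $\NP\not\subseteq\FML[n^c]$ for all $c\in\N$. The analogous
statements for $B_2$-formulas and for branching programs hold with size
$n^{2+o(1)}$.
\end{theorem}

The size bound in such a hypothesis is called the {\em magnification
threshold}. Atserias and M\"uller~\cite{am} point to two obstacles. No explicit
problem, sparse or not, is known to lie above the thresholds of
Theorem~\ref{thm:cjw}. And most lower bound proofs {\em localize}~\cite{beyond}:
they tolerate oracle gates of small fan-in, whereas sparse problems become easy
once such gates are allowed.

\subsection{Uniform magnification}

Atserias and M\"uller suggest uniformity as a way forward. For a problem $Q$,
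let $\delta$-$Q$ be the promise problem of telling the $n$-bit members of $Q$
from the strings that have Hamming distance at least $\delta n$ from all of
them. Let $\MCSP[\sigma]$ be the set of truth tables of $\ell$-variable
functions with circuits of size $\sigma(\ell)$. It is $2^{n^{o(1)}}$-sparse
when $\sigma(\ell)\le 2^{o(\ell)}$.

\begin{theorem}[\cite{am}]\label{thm:am}
If $n^{-\epsilon}\text{-}\MCSP[\sigma]\notin\PU[n^{1+\epsilon+o(1)}]$ for some
$\epsilon>0$ and some $\sigma(\ell)\le2^{o(\ell)}$, then $\P\neq\NP^{\oplus\P}$.
\end{theorem}

McKay, Murray and Williams~\cite{mmw} proved related statements for streaming
algorithms. The attraction of the uniform setting is that strong lower bounds
are known there.

\begin{theorem}[\cite{sw}]\label{thm:sw}
$\P\not\subseteq\PU[n^c]$ for all $c\in\N$.
\end{theorem}

The proof, by Santhanam and Williams, names no hard problem and gives no bound
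on the exponent of its running time. Accordingly, \cite{am} raises two
questions.
\begin{enumerate}\itemsep=0pt
\item[(Q1)] Can such a lower bound be proved for an explicit problem in $\P$?
\item[(Q2)] Does Theorem~\ref{thm:am} hold with an arbitrary
$2^{n^{o(1)}}$-sparse problem in place of $\MCSP[\sigma]$?
\end{enumerate}

\subsection{Iterated circuits}

The closest earlier result on (Q1) is due to Murray and Williams~\cite{mw}. Up
to the input format, it concerns the following problem. Fix a rational
$0<\epsilon\le1$, and write $C^t$ for the $t$-fold composition of $C$ with
itself.

\problem{$\Iter_\epsilon$}
{an $n$-bit string $\langle C,t,i\rangle\,x\,0\cdots0$, where $C$ is a circuit
with $m$ inputs and $m$ outputs, $1\le t\le n^\epsilon$, $i\in[m]$ and
$x\in\{0,1\}^m$.}
{is the $i$-th bit of $C^t(x)$ equal to 1?}

Here $\langle C,t,i\rangle$ is a standard self-delimiting code. It has length
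$O(s\log s+\log t)$ when $C$ has size $s$. A random access machine decides
$\Iter_\epsilon$ in time $n^{1+\epsilon}(\log n)^{O(1)}$.

\begin{theorem}[\cite{mw}]\label{thm:mw}
$\Iter_\epsilon$ has no logspace-uniform circuits of size $n^{1+o(1)}$.
\end{theorem}

Their method is called {\em easiness amplification}. Hardwiring $C$ into an
almost linear circuit for $\Iter_\epsilon$ gives a circuit for $C^t$ that is
barely larger than $C$, and this step can be repeated. Almost linear size is
essential to this argument. With size $n^3$, each round cubes the size of the
circuit and nothing is gained.

\subsection{This work}

Our main result is that, for formulas, amplification still works at cubic size.

\begin{theorem}\label{thm:main}
For every rational $0<\epsilon\le1$, the problem $\Iter_\epsilon$ has no
small-space uniform
\begin{enumerate}\itemsep=0pt
\item[(a)] formulas of size $n^{3+o(1)}$,
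\item[(b)] $B_2$-formulas of size $n^{2+o(1)}$,
\item[(c)] branching programs of size $n^{2+o(1)}$.
\end{enumerate}
\end{theorem}

So for each small-space uniform family of formulas for $\Iter_\epsilon$ there is
a $\delta>0$ such that its size exceeds $n^{3+\delta}$ infinitely often. In
particular, $\Iter_\epsilon$ has no logspace-uniform circuits of depth
$(3+o(1))\log n$. To our knowledge these are the first lower bounds for an
explicit problem in $\P$ that pass the exponents of H\aa stad and Nechiporuk
under logspace uniformity. Bathie and Williams~\cite{bw} obtained depth bounds
above $3\log n$ for SAT, under a much stricter notion of uniformity. In
Theorem~\ref{thm:main} the machine that prints the formulas may run for an
arbitrary polynomial time, far longer than it takes to solve the problem.

The idea is to spread each input bit of $C$ over a long parity, as in Andreev's
function. Restricting the parities shrinks a formula by a factor of almost
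$n^2$. If the formula had subcubic size, this would compress every circuit,
which is impossible; that is the classical lower bound. At cubic size the
compression only breaks even. But breaking even suffices for amplification,
because what comes back is a circuit for $C^t$ and not just for $C$. To use
this we need a deterministic algorithm that finds the restriction and the
shrunken formula. Section~\ref{sec:easy} gives it for (b) and (c), and
Section~\ref{sec:shrink} for (a). Section~\ref{sec:amp} derives
Theorem~\ref{thm:main} from the following speed-up, which also applies to
$\P$-uniform and to non-uniform families. As usual, $\TISP$ is the class of
problems decidable simultaneously in polynomial time and space $n^{o(1)}$.

\begin{theorem}\label{thm:speed}
Suppose $\Iter_\epsilon$ has formulas of size $n^{3+o(1)}$, or $B_2$-formulas or
branching programs of size $n^{2+o(1)}$. Then there is $d\in\N$ such that
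$\TISP\subseteq\SIZE[n^d]$. If the family is $\P$-uniform, then there is
$d\in\N$ such that $\TISP\subseteq\TIME[n^d]$.
\end{theorem}

In the second case, for example, $k$-cliques could be detected in time $O(n^d)$
for every fixed $k$.

Section~\ref{sec:sparse} turns to (Q2). The threshold of Theorem~\ref{thm:am} is
passed, unconditionally and by any polynomial margin, by a sparse problem in
$\P$.

\begin{theorem}\label{thm:sparse}
For every $c\in\N$ there is a $2^{n^{o(1)}}$-sparse problem $Q\in\P$ such that
$$\textstyle\frac14\text{-}Q\notin\PU[n^c].$$
\end{theorem}

For sparsity $2^{n^\gamma}$ with a fixed $\gamma>0$, one could encode and pad
the problem from Theorem~\ref{thm:sw}. Sparsity $2^{n^{o(1)}}$ takes an
additional argument. The bound does not localize (Corollary~\ref{cor:local}),
which confirms an expectation in~\cite{am}. It also shows that a positive answer
to (Q2) is {\em equivalent} to $\P\neq\NP^{\oplus\P}$ and has no relativizing
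proof (Corollary~\ref{cor:general}).

These results fall short of the goal of magnification. We prove no
unconditional non-uniform lower bound and no separation of standard complexity
classes. Question (Q1) is answered for small-space uniformity at the thresholds
of Theorem~\ref{thm:cjw}. For $\P$-uniform circuits it remains open.

\section{An easy example}\label{sec:easy}

We first isolate what is needed from a model of computation, and check it in the
two easy cases. A {\em device} is a formula, a $B_2$-formula or a branching
program, according to the model. Arrange $mr$ variables $x_{j,l}$, for
$j\in[m]$ and $l\in[r]$, in $m$ {\em blocks} of length $r$. Let
$\parity(x)\in\{0,1\}^m$ have $j$-th bit $x_{j,1}\oplus\cdots\oplus x_{j,r}$.

\begin{definition}\label{df:shrink}
A model {\em shrinks effectively with exponent $\Gamma$} if there is $e\in\N$
such that for every $\eta>0$ some deterministic algorithm does the following. It
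is given $1^m,1^r$ and a device of size $s$ that computes $f(\parity(x))$ for
some $f:\{0,1\}^m\to\{0,1\}$. It outputs a circuit for $f$ of size
$$O_\eta(s/r^{\Gamma-\eta}+m),$$
and it runs in time $O_\eta(N^e)$ on inputs of length $N$.
\end{definition}

It will matter that $e$ does not depend on $\eta$.

\begin{proposition}\label{prop:easy}
Branching programs and $B_2$-formulas shrink effectively with exponent~1.
\end{proposition}

\begin{proof}
In each block keep a variable with the fewest occurrences, and set the others to
0. The result computes $f$ of the kept variables. These occur $u\le s/r$ times
in total.

In a branching program, bypass the nodes that query a fixed variable. Each of
the $u$ remaining nodes becomes a selector of constant size. In a $B_2$-formula,
evaluate the subformulas without variables. A gate with a constant argument
computes a unary function, and so does a chain of such gates. What remains is a
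tree with at most $u$ binary gates and a unary function on each edge. In both
cases we obtain a circuit of size $O(u+m)$ in polynomial time.
\end{proof}

\section{Effective shrinkage}\label{sec:shrink}

This section proves the corresponding statement for formulas.

\begin{theorem}\label{thm:shrink}
Formulas shrink effectively with exponent 2.
\end{theorem}

The shrinkage theorem says that a small formula exists, and we have to find one.
We cut the formula into pieces of constant size, which can be minimized by brute
force. The method of cutting and restricting in rounds is due to Impagliazzo,
Meka and Zuckerman~\cite{imz}. Other algorithmic forms of shrinkage appear in
satisfiability algorithms~\cite{cks,talsat}.

\subsection{Preliminaries}

In this section negations are pushed to the leaves. So leaves are literals or
constants, and inner gates are binary $\wedge,\vee$. Let $|F|$ be the number of
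leaves of $F$. Let $L(f)$ be the least number of non-constant leaves in a
formula for $f$. A {\em $p$-random restriction} independently leaves each
variable free with probability $p$, and otherwise fixes it to a uniform bit.

\begin{theorem}[\cite{tal}, improving \cite{hastad}]\label{thm:tal}
For every Boolean function $f$, every $0<p\le1$ and a $p$-random restriction
$\rho$,
$$\E[L(f\res\rho)]\le O\big(p^2L(f)+p\sqrt{L(f)}\big).$$
\end{theorem}

The next lemma is a variant of the decompositions in \cite{imz,talq}.

\begin{lemma}\label{lem:cut}
Given a formula $F$ and $\ell\ge1$, one can compute in polynomial time formulas
$F_1,\ldots,F_t$ and a monotone formula $G$ whose leaves are $t$ distinct
variables, such that
$$F\equiv G(F_1,\ldots,F_t),\qquad t\le7|F|/\ell+1,\qquad |F_i|\le3\ell
\ \text{ for all }i\in[t].$$
\end{lemma}

\begin{proof}
If $|F|\le\ell$, take $t=1$. Otherwise call a node {\em heavy} if its subformula
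has more than $\ell$ leaves. The {\em type} of a heavy node is its number of
heavy children. The nodes of type 0 root disjoint subformulas with more than
$\ell$ and at most $2\ell$ leaves. So there are $a\le|F|/\ell$ of them, and
$a-1$ nodes of type 2. The nodes of type 1 form fewer than $2a$ maximal paths.

Each node of type 1 has a {\em side formula} with at most $\ell$ leaves, rooted
at its non-heavy child. Cut each path into segments, closing a segment as soon
as its side formulas have more than $\ell$ leaves in total. There are at most
$|F|/\ell+2a\le3|F|/\ell$ segments. A segment with its side formulas is a formula
$P(x,u)$ with at most $2\ell+1$ leaves, where $u$ stands for the heavy node just
below it. Since $P$ is monotone in $u$,
$$P(x,u)\equiv P(x,0)\vee\big(P(x,1)\wedge u\big).$$
Make this replacement for every segment, noting that $u$ still occurs once. Let
the $F_i$ be the formulas $P(x,0)$ and $P(x,1)$ together with the subformulas at
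the nodes of type 0.
\end{proof}

\subsection{Construction}

\begin{lemma}\label{lem:step}
There are $c_0,e_0\in\N$ such that for every integer $q\ge16$ some deterministic
algorithm does the following in time $O_q(N^{e_0})$. It is given a set of
variables partitioned into groups of size $q$, and a formula $F$ in these
variables. It outputs a restriction $\rho$ that leaves exactly one variable of
each group free, and a formula $F'\equiv F\res\rho$ with
$$|F'|\le c_0(\log q)^2\cdot\big(|F|/q^2+1\big).$$
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:cut} with $\ell:=q^2$. Choose $\rho$ at random:
independently in each group, leave a uniformly chosen variable free and fix the
others to uniform bits.\medskip

\noindent{\em Claim:} $\E[L(F_i\res\rho)]\le O((\log q)^2)$ for every
$i\in[t]$.\medskip

\noindent{\em Proof of the claim:} Let $p:=4\ln q/q\le1$ and let $\rho'$ be a
$p$-random restriction. In each group where $\rho'$ leaves some variable free,
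keep a uniformly chosen one of these free and fix the rest to uniform bits. In
each other group, set a uniformly chosen variable free. By symmetry, the result
is distributed as $\rho$.

The formula $F_i$ meets at most $3q^2$ groups. Suppose $\rho'$ leaves a variable
free in each of them. Then $F_i\res\rho$ is a restriction of $F_i\res\rho'$, so
$L(F_i\res\rho)\le L(F_i\res\rho')$. The contrary event has probability at most
$3q^2(1-p)^q\le3q^{-2}$, and $L(F_i\res\rho)\le3q^2$ always holds. By
Theorem~\ref{thm:tal},
$$\E[L(F_i\res\rho)]\le O(p^2q^2+pq)+9\le O((\log q)^2).\eqno{\dashv}$$

Thus $\Psi(\rho):=\sum_{i\in[t]}(L(F_i\res\rho)+1)$ has expectation
$O(t(\log q)^2)$. Fix $\rho$ one group at a time. Each time choose, among the
$q2^{q-1}$ options, one that minimizes the conditional expectation of $\Psi$.
Each summand concerns a formula with at most $3q^2$ leaves and depends on at most
$3q^2$ groups. So its conditional expectation is found exactly by a brute force
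search whose length depends only on $q$. We end with a restriction $\rho$ such
that $\Psi(\rho)\le\E[\Psi]$.

Replace each $F_i\res\rho$ by a smallest equivalent formula, again by brute
force, and substitute these into $G$. The result $F'$ has at most $\Psi(\rho)$
leaves. The number of brute force searches is a fixed polynomial in $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shrink}]
We can assume $\eta\le1$. Choose $q\ge16$ with $c_0(\log q)^2\le q^\eta$, and put
$\lambda:=q^{\eta-2}\le1/2$. Let $F$ have size $s$ and compute $f(\parity(x))$.
Choose $h$ with $q^h\le r<q^{h+1}$, and in each block set all but $q^h$ variables
to 0.

Apply Lemma~\ref{lem:step} $h$ times, always with groups that lie inside blocks.
One application turns a formula with $S$ leaves into one with at most
$\lambda S+q^\eta$ leaves. So all intermediate formulas have $O_\eta(s)$ leaves,
and the last one has at most
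$$\lambda^hs+2q^\eta\le q^2\cdot s/r^{2-\eta}+2q^\eta.$$
Exactly one variable of each block is still free. The parity of the $j$-th block
is that variable or its negation, and the restriction tells us which. Substitute
$y_j$ or $\neg y_j$ for the variable accordingly. This gives a formula for
$f(y_1,\ldots,y_m)$. Since $h\le\log r$, the exponent of the running time does
not depend on $\eta$.
\end{proof}

\section{Explicit lower bounds}\label{sec:amp}

Throughout this section we fix
\begin{enumerate}\itemsep=0pt
\item[--] one of the three models, with $\Gamma:=2$ for formulas and $\Gamma:=1$
otherwise;
\item[--] a family $(F_n)_n$ in this model, of size $n^{1+\Gamma+o(1)}$, that
decides $\Iter_\epsilon$ for all large $n$.
\end{enumerate}
By Proposition~\ref{prop:easy} and Theorem~\ref{thm:shrink}, the model shrinks
effectively with exponent $\Gamma$. Call a circuit {\em $n$-small} if its size is
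at most $n/(\log n)^2$.

\subsection{One round}

\begin{lemma}\label{lem:round}
There is $e_1\in\N$ such that for every rational $0<\eta<1$ some deterministic
algorithm does the following for all large $n$, in time $O_\eta(n^{e_1})$. It is
given $1^n$, $F_n$ and an $n$-small circuit $C$ with $m\le n^{\eta/4}$ inputs and
$m$ outputs. It outputs a $\lceil n^{1+3\eta}\rceil$-small circuit for $C^t$,
where $t:=\lfloor n^\epsilon\rfloor$.
\end{lemma}

\begin{proof}
Let $r:=\lfloor n/(m(\log n)^2)\rfloor$, so $r\ge n/(2m(\log n)^2)$. Define a
circuit $C_*$ with $mr$ inputs and $mr$ outputs, both arranged in $m$ blocks of
length $r$. On input $x$ it computes $C(\parity(x))$. It writes the $j$-th bit of
the result to position $(j,1)$, and 0 to all other positions. Then
$\parity(C_*(x))=C(\parity(x))$. Hence, for every $i\in[m]$,
\begin{equation}\label{eq:lift}
\text{bit $(i,1)$ of }C_*^t(x)\ =\ \text{bit $i$ of }C^t(\parity(x)).
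\end{equation}

The circuit $C_*$ has size $O(n/(\log n)^2)$. So the string
$\langle C_*,t,(i,1)\rangle\,x$ has length $O(n/\log n)$, and it can be padded to
an $n$-bit instance of $\Iter_\epsilon$. Hardwire all bits of this instance
except $x$ into $F_n$. By \eqref{eq:lift} the result computes $f_i(\parity(x))$,
where $f_i$ is the $i$-th output of $C^t$. It has size at most
$n^{1+\Gamma+\eta}$. Effective shrinkage yields a circuit for $f_i$ of size
$$O_\eta\big(n^{1+\Gamma+\eta}\cdot r^{\eta-\Gamma}+m\big)
\le O_\eta\big(n^{1+2\eta}\,m^2(\log n)^4\big),$$
where we used $r^\eta\le n^\eta$ and $\Gamma\le2$. Together the $m$ circuits
compute $C^t$ and have size $O_\eta(n^{1+11\eta/4}(\log n)^4)$. This is
$\lceil n^{1+3\eta}\rceil$-small for large $n$.

The algorithm of Definition~\ref{df:shrink} is called $m\le n$ times, on inputs
of length at most $n^5$. So $e_1$ does not depend on $\eta$.
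\end{proof}

\subsection{The speed-up}

\begin{proof}[Proof of Theorem~\ref{thm:speed}]
Let $M$ be a Turing machine with a read-only input tape that runs in time $N^a$
and space $N^{o(1)}$ on inputs of large length $N$. We can assume that halting
configurations are their own successors. Put $h:=\lceil a/\epsilon\rceil$ and
choose a rational $0<\eta<1$ with $(1+4\eta)^h\le2$. Define
$$n_0:=N^2,\qquad n_{j+1}:=\lceil n_j^{1+3\eta}\rceil,\qquad
m:=\lfloor n_0^{\eta/4}\rfloor.$$
For large $N$ we have $N^2\le n_j\le N^4$ for all $j\le h$.

Let $z$ be an input of large length $N$. A configuration of $M$ on $z$ consists
of the state, the head positions and the contents of the work tapes, so it fits
into $m$ bits. Build a circuit $C_0$, with $z$ hardwired, that maps each
configuration to its successor. Reading the input symbol takes $O(N\log N)$
gates and the rest takes $O(m)$. So $C_0$ is $n_0$-small.

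For $j=0,\ldots,h-1$ apply Lemma~\ref{lem:round} to $F_{n_j}$ and $C_j$. This is
possible because $m\le n_j^{\eta/4}$, and it gives an $n_{j+1}$-small circuit
$C_{j+1}$. The last circuit $C_h$ computes $C_0^T$ for
$$T=\prod_{j<h}\lfloor n_j^\epsilon\rfloor\ge N^{\epsilon h}\ge N^a.$$
So one evaluation of $C_h$ on the initial configuration tells whether $M$
accepts $z$.

Given $F_{n_0},\ldots,F_{n_{h-1}}$, all of this takes time $O(N^{d_0})$. Here
$d_0$ depends only on $e_1$; the machine $M$ affects only the hidden constant and
how large $N$ must be. The lengths $n_j$ do not depend on the bits of $z$.
Hardwiring the $h$ devices therefore gives circuits of size $N^d$ for large $N$,
with $d$ independent of $M$. If $F_n$ can be printed in time $O(n^b)$, then we
compute the $h$ devices in time $O(N^{4b})$ instead. The total time
$O(N^{d_0}+N^{4b})$ again has an exponent independent of $M$.
\end{proof}

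\subsection{The lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $(F_n)_n$ is small-space uniform, and let $Q\in\P$. The circuit
value problem is $\P$-complete under logspace reductions~\cite{cvp}, and it
reduces to $\Iter_\epsilon$ by taking $t=1$. So there is a logspace reduction $R$
from $Q$ to $\Iter_\epsilon$, and by padding we can assume $|R(z)|\ge|z|$.

To decide whether a long string $z$ is in $Q$, evaluate $F_{|R(z)|}$ on $R(z)$.
Evaluation takes logarithmic space. This is clear for branching programs, and it
is Lynch's theorem~\cite{lynch} for formulas and $B_2$-formulas. Whenever the
evaluation needs a bit of $R(z)$ or of $F_{|R(z)|}$, recompute that bit from
scratch. This takes polynomial time and space $|z|^{o(1)}$. Hence
$\P\subseteq\TISP$.

The family is in particular $\P$-uniform. So Theorem~\ref{thm:speed} gives
$\P\subseteq\TIME[n^d]$ for some $d\in\N$, which contradicts the time hierarchy
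theorem.
\end{proof}

\paragraph{Discussion} The space bound on the printing machine is used only in
this last proof, to place $\P$ inside the class that is sped up. By
Theorem~\ref{thm:speed}, the three bounds hold for $\P$-uniform families unless
all of logspace lies in one class $\TIME[n^d]$. They hold for arbitrary families
unless all of logspace lies in one class $\SIZE[n^d]$. The margin $\delta$ in
$n^{3+\delta}$ depends on the family, because a slower printing machine calls for
more rounds, and each round loses a little.

\section{A sparse lower bound}\label{sec:sparse}

This section proves Theorem~\ref{thm:sparse}. As in~\cite{sw}, we ask whether the
descriptions of uniform circuits are themselves computed by small circuits. If
they are, we can diagonalize using few inputs. If they are not, a description is
itself a hard sparse problem. The difficulty is that the rate of compression may
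tend to $n^{o(1)}$ too slowly to be computed. We deal with this by delayed
diagonalization in the manner of Ladner~\cite{ladner}.

\subsection{Preliminaries}

Fix $c\ge2$. In this section $n=4^m$ with $m\ge4$, and the problems we define
contain no strings of other lengths.

We use a Reed--Solomon code concatenated with the Hadamard code. Identify
$\F_{2^m}$ with $\F_2^m$ as a vector space. For a binary string $w$ of length
$\ell<\sqrt n/2$, let
$$f_w(X):=X^\ell+\sum_{i\in[\ell]}w_iX^{i-1},\qquad
E_n(w):=\big(f_w(\alpha)\cdot\beta\big)_{\alpha\in\F_{2^m},\,\beta\in\F_2^m}
\in\{0,1\}^n,$$
where the dot is the inner product modulo 2. If $w\neq w'$, then $f_w$ and
$f_{w'}$ differ on more than half of all $\alpha$. So $E_n(w)$ and $E_n(w')$ have
distance more than $n/4$. The map $E_n$ can be computed and inverted in time
polynomial in $n$. On strings of a fixed length $\ell\ge1$ it is affine over
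$\F_2$, so it has circuits of size $O(n\ell)$.

For large $n$, the code of a circuit of size at most $n^c$ can be padded to
length exactly $n^{c+1}$. View a string $z$ of this length as the truth table of
a function of $(c+1)\log n$ variables. A {\em name} of $z$ is the code of a
circuit that computes this function. Let $\kappa(z)$ be the length of a shortest
name; it can be computed by exhaustive search. If $w$ names the padded code of a
circuit with $n$ inputs and one output, call that circuit $C_{n,w}$. Otherwise
let $C_{n,w}$ be the constant 0.

Let $M_1,M_2,\ldots$ be an effective list of clocked polynomial time machines
that map $1^n$ to a string of length $n^{c+1}$. We arrange that each polynomial
time computable map of this kind occurs infinitely often in the list.

\subsection{The lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Consider the following process, which has no input and runs in stages
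$j=1,2,\ldots$. Let $t_j$ be the step at which stage $j$ begins. The stage tries
the lengths $n\ge t_j$ in increasing order, until it finds one with
\begin{equation}\label{eq:found}
\kappa(M_j(1^n))\le n^{1/(j+2)}.
\end{equation}
It calls this length $n_j$, waits until the process has made more than $n_j$
steps, and ends.\medskip

\noindent{\em Case 1: every stage ends.} Let $j(n)$ be the stage that is running
at step $n$, and let $k(n):=\lfloor n^{1/(j(n)+2)}\rfloor$. Then $k(n)$ is
computable in time polynomial in $n$, and $k(n)\le n^{1/3}<\sqrt n/2$. Since
$j(n)\to\infty$, we have $k(n)\le n^{o(1)}$. Define
$$Q:=\big\{E_n(w)\ \big|\ |w|\le k(n)\text{ and }C_{n,w}(E_n(w))=0\big\}.$$
This problem is $2^{k(n)+1}$-sparse. It is decidable in time $n^{O(c)}$: recover
$w$, write down the string it names, and evaluate $C_{n,w}$.

Suppose $(C_n)_n$ is a $\P$-uniform family of size at most $n^c$ for
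$\frac14$-$Q$. There are arbitrarily large $j$ such that $M_j(1^n)$ is the padded
code of $C_n$ for all $n$ above some bound independent of $j$. Take such a $j$
and let $n:=n_j$. Since $t_j\le n<t_{j+1}$, we have $j(n)=j$. By \eqref{eq:found}
there is $w$ with $|w|\le k(n)$ and $C_{n,w}=C_n$. Let $x:=E_n(w)$. If $C_n(x)=0$,
then $x\in Q$. If $C_n(x)=1$, then $x$ is a codeword outside $Q$, so it has
distance more than $n/4$ from every $n$-bit member of $Q$. Either way $C_n$ errs
on $x$. This happens for arbitrarily large $n$, a contradiction.\medskip

\noindent{\em Case 2: some stage $j$ never ends.} Then \eqref{eq:found} fails at
all large lengths. Put $N:=n^{(c+1)(j+2)}$, which is again a power of 4, and
$z_n:=M_j(1^N)$. For all large $n$,
\begin{equation}\label{eq:hard}
\kappa(z_n)>N^{1/(j+2)}=n^{c+1}.
\end{equation}
The string $z_n$ is the truth table of a function $g_n$ of
$k(n):=(c+1)\log N\le O(\log n)$ variables. Using only those $n$ with
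$k(n)<\sqrt n/2$, define
$$Q:=\big\{E_n(w)\ \big|\ |w|=k(n)\text{ and }g_n(w)=1\big\}.$$
This problem is $n^{O(1)}$-sparse and belongs to $\P$. Suppose a circuit of size
at most $n^c$ solves $\frac14$-$Q$ at length $n$. Composing it with $E_n$ gives a
circuit for $g_n$ of size $n^c+O(n\log n)$. Its code is a name of $z_n$ of length
$O(n^c\log n)$. For large $n$ this contradicts \eqref{eq:hard}.
\end{proof}

\begin{remark}
The problem defined in Case 1 is explicit, and so is its time bound. In Case 2,
\eqref{eq:hard} shows that $\mathsf E$ needs circuits of exponential size on an
arithmetic progression of lengths, and hence, by padding, on all large lengths.
Then $\P=\mathsf{BPP}$ by~\cite{iw}. So either the problem of Case~1 answers (Q1)
in full for the given $c$, or $\P=\mathsf{BPP}$.
\end{remark}

\subsection{Consequences for uniform magnification}

Chen et al.~\cite{beyond} gave a formula lower bound that does not localize, for
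a problem in $\mathsf E$. Theorem~\ref{thm:sparse} gives a uniform circuit lower
bound that does not localize, for a sparse problem in $\P$.

\begin{corollary}\label{cor:local}
For a suitable oracle, the problem $Q$ constructed above is decided by a
$\P$-uniform conjunction of $n$ oracle gates, each of fan-in $n^{o(1)}$.
\end{corollary}

\begin{proof}
In both cases the $n$-bit members of $Q$ are codewords $E_n(w)$ with
$|w|\le k(n)\le n^{o(1)}$, and $k(n)$ is computable in time polynomial in $n$. Let
$I$ consist of the positions $(\alpha,\beta)$ where $\alpha$ is one of the first
$k(n)+1$ field elements and $\beta$ is a unit vector. Then $|I|\le n^{o(1)}$. By
interpolation, a member $y$ of $Q$ is determined by its restriction $y_I$. Take
the oracle
$$K:=\big\{\langle n,y_I,i,y_i\rangle\ \big|\ y\in Q\cap\{0,1\}^n,\ i\in[n]\big\}.$$
An $n$-bit string $x$ is in $Q$ if and only if $\langle n,x_I,i,x_i\rangle\in K$
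for all $i\in[n]$.
\end{proof}

\begin{corollary}\label{cor:general}
The following are equivalent.
\begin{enumerate}\itemsep=0pt
\item[(a)] For all $\epsilon>0$ and all $2^{n^{o(1)}}$-sparse $Q\in\NP$: if
$n^{-\epsilon}\text{-}Q\notin\PU[n^{1+\epsilon+o(1)}]$, then
$\P\neq\NP^{\oplus\P}$.
\item[(b)] $\P\neq\NP^{\oplus\P}$.
\end{enumerate}
Moreover, (a) is false relative to some oracle.
\end{corollary}

\begin{proof}
Clearly (b) implies (a). Conversely, take $\epsilon:=1/2$ and the problem $Q$ of
Theorem~\ref{thm:sparse} for $c=2$. For large $n$, a circuit for
$n^{-\epsilon}$-$Q$ also solves $\frac14$-$Q$. So $Q$ satisfies the hypothesis in
(a), and (b) follows.

The proof of Theorem~\ref{thm:sparse} goes through when all machines and
circuits, including names, have access to an oracle and oracle gates are charged
their fan-in. So the equivalence holds relative to every oracle. Relative to a
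$\mathsf{PSPACE}$-complete oracle, (b) is false.
\end{proof}

\paragraph{Discussion} For non-uniform magnification, sparsity is all that is
needed of a problem in $\NP$. For uniform magnification, a relativizing proof
must use more. In the case of $\MCSP[\sigma]$, each bit of a member can be
recovered from a short description in time $n^{o(1)}$. For the problems
constructed here, testing whether a short description yields a member takes
time beyond the size bound $n^c$. A proof of $\P\neq\NP^{\oplus\P}$ through
Theorem~\ref{thm:am} would have to close this gap.

\end{document}
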